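\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{dummy}{anything}[section]
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{proposition}[dummy]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{nonum}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[dummy]{Definition}
\newtheorem{example}[dummy]{Example}
\newtheorem{remark}[dummy]{Remark}
\newtheorem*{question}{Question}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\wX}{\widetilde X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\bM}{\overline{\mathcal M}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\bd}{\partial}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
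\DeclareMathOperator{\sr}{\mathfrak{sr}}

\begin{document}

\title{Non-smoothable $2$-knots in the $4$-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
We construct infinitely many locally flat $2$-spheres in $S^4$ which are not topologically equivalent to any smooth knot. They all become equivalent to a single twist-spun knot after a fixed number of stabilizations of the ambient manifold by $S^2\times S^2$.
\end{abstract}
\maketitle

\section{Introduction}
Locally flat surfaces which cannot be smoothed have been known since the 1980s (see Kuga \cite{Ku} and Rudolph \cite{Ru}). Those examples represent non-zero homology classes. The first examples in the $4$-sphere were found only recently, by Conway and Galvin \cite{CG}. Their surfaces have knot group of order two, so they are non-orientable, and the obstruction comes from a definite intersection form on the double branched cover. The cyclic branched covers of an orientable surface in $S^4$ have signature zero, and to our knowledge no orientable example has been found.

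\begin{question}
Is every locally flat $2$-sphere in $S^4$ topologically equivalent to a smooth one?
\end{question}

We show that the answer is no. The candidates come from surgery theory, and are related to the following result (see also \cite{KPR}, and \cite[Chapters 11 and 17]{Hi} for $2$-knots with finite commutator subgroup).

\begin{nonum}[Kwasik and Schultz {\cite[Theorem 1.2]{KS}}]
Let $L$ be a lens space with non-trivial fundamental group. There are infinitely many closed topological $4$-manifolds which are simple homotopy equivalent to $L\times S^1$ and pairwise not homeomorphic.
\end{nonum}

Our construction uses Hambleton's stable range \cite{Ha} for the surgery group $L_5(\bZ\pi)$. If an element is represented by a unitary matrix of rank $r$, then so are all its multiples, and they can all be realized on the same $r$ copies of $S^2\times S^2$. Hambleton uses this, with the realization theorem of Cappell and Shaneson \cite{CS}, to remove surgery obstructions by a bounded stabilization. We use it in the other direction. We stabilize one smooth knot $r$ times, and then destabilize it topologically along the powers of one matrix. This gives a sequence of knots with a common smooth stabilization, but with $\rho$-invariants tending to infinity.

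\begin{thma}
Let $K_0\subset S^4$ be the $2$-twist spin of a non-trivial $2$-bridge knot. There exist an integer $r$, and locally flat $2$-spheres $K_k\subset S^4$ for $k\geq 1$, with the following properties.
\begin{enumerate}
\item The exterior of $K_k$ is simple homotopy equivalent to the exterior of $K_0$, relative to the boundary.
\item The pairs $(S^4\# r(S^2\times S^2),K_k)$ and $(S^4\# r(S^2\times S^2),K_0)$ are homeomorphic for all $k$.
\item For all large $k$, the exterior of $K_k$ admits no smooth structure, and $K_k$ is not a smooth submanifold in any smoothing of $S^4$.
\end{enumerate}
Infinitely many of the $K_k$ are pairwise inequivalent.
\end{thma}

\begin{example}
Starting from the trefoil, we obtain infinitely many non-smoothable $2$-knots with group $\langle a,t\mid a^3=1,\ tat^{-1}=a^{-1}\rangle$.
\end{example}

Part (3) needs a new restriction on smooth $4$-manifolds. A manifold $X$ homotopy equivalent to $L\times S^1$ has an integer invariant $\rho_\chi(X)$ for each character $\chi$ of $\pi_1(L)$ (see Definition \ref{def:rho}).

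\begin{thmb}
Let $L$ be a lens space whose fundamental group has odd order $p\geq 3$. There is a constant $c(L)$ with the following property. If $X$ is a closed smooth $4$-manifold with a homotopy equivalence $X\to L\times S^1$, then $\rho_\chi(X)\leq c(L)$ for at least one non-trivial character $\chi$.
\end{thmb}

\begin{remark}
For each such $L$ we also obtain infinitely many non-smoothable closed $4$-manifolds homotopy equivalent to $L\times S^1$. Their Euler characteristic, signature and Kirby--Siebenmann invariant all vanish.
\end{remark}

To prove Theorem B we study the $SU(2)$ instantons of charge one on the infinite cyclic cover $\wX$. The concentrated instantons give a copy of $\wX$ as the boundary of the moduli space. The only further degeneration that matters is a breaking through an abelian flat connection, and we show that large $\rho$-invariants rule this out. A cross-section of $\wX$ then bounds over $B\bZ/p$, which is impossible.

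The cobordism method is due to Donaldson \cite{D1,D2}, and gauge theory on periodic ends is due to Taubes \cite{T}. The use of $\rho$-invariants of lens spaces to control the ends of a moduli space goes back to Fintushel and Stern \cite{FS} and Furuta \cite{Fu}. Taniguchi \cite{Ta1,Ta2} has studied instantons on periodic ends with non-trivial flat limits, and has applied Chern--Simons theory to Seifert hypersurfaces of smooth $2$-knots. The admissibility hypothesis of \cite{T} fails in our setting, so we prove the index, decay and compactness results that we need. We take the gluing construction from the literature, and verify its requirements in Proposition \ref{prop:collar}.

\tableofcontents

\section{The codimension one $\rho$-invariant}
Throughout the paper $C$ is a cyclic group of odd order $p\geq 3$, and $L$ is an oriented lens space with $\pi_1(L)=C$. A character $\chi\colon C\to U(1)$ defines a local system $\bC_\chi$ on any space over $BC$. We write $\sign_\chi$ for the corresponding twisted signature, and $\sign$ for the ordinary signature.

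A \emph{marked manifold} is a closed topological $4$-manifold $X$ with a homotopy equivalence $X\to L\times S^1$, which we use to orient $X$. Let $\wX$ denote the infinite cyclic cover and $T$ the generating deck transformation. The marking lifts to a proper homotopy equivalence $\wX\to L\times\bR$. In particular,
$$H_1(\wX;\bC_\chi)=H_2(\wX;\bC_\chi)=0\quad\text{for all }\chi.$$

A \emph{cross-section} $Y\subset\wX$ is a lift of a transverse preimage of a point, under a map $X\to S^1$ in the given homotopy class (see \cite[\S 9.5]{FQ} for topological transversality). It divides $\wX$ into two halves $\wX_-$ and $\wX_+$. We orient $Y$ as the boundary of $\wX_-$, and use the same convention for $L\subset L\times\bR$. Then $Y$ and $L$ represent the same generator of $\Omega_3(BC)=H_3(C;\bZ)\cong\bZ/p$.

\begin{definition}\label{def:rho}
Let $U$ be a compact oriented $4$-manifold over $BC$ with $\bd U=Y\sqcup -L$. We define
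$$\rho_\chi(X)=\sign_\chi(U)-\sign(U).$$
\end{definition}

\begin{lemma}\label{lem:rho}
The integer $\rho_\chi(X)$ is independent of the choice of $Y$, and of the smooth or topological manifold $U$. It depends on the marking only through the orientation and the isomorphism $\pi_1(X)\cong C\times\bZ$.
\end{lemma}
\begin{proof}
For a closed topological $4$-manifold over $BC$ we have $\sign_\chi=\sign$, since $\Omega^{Top}_4(BC)\otimes\bQ=\Omega^{Top}_4\otimes\bQ$. Novikov additivity then gives independence of $U$. After a translation, any two cross-sections cobound a compact submanifold of $\wX$. Its intersection forms all vanish, because $H_2(\wX;\bC_\chi)=0$. This gives independence of $Y$, and the last statement is clear from the definition.
\end{proof}

\section{A stable range for $2$-knots}\label{sec:knots}
Every lens space $L$ as above is the double branched cover of a $2$-bridge knot, and every non-trivial $2$-bridge knot arises in this way. Let $K_0\subset S^4$ be the $2$-twist spin of this knot, let $E_0$ be its exterior, and put $X_0=E_0\cup (S^1\times B^3)$. By Zeeman \cite{Z}, $X_0$ is the mapping torus of the covering involution $\tau$ of $L$, which acts on $C$ by inversion. Hence
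$$\pi:=\pi_1(E_0)=\pi_1(X_0)=C\rtimes\bZ.$$
The double cover of $X_0$ is $L\times S^1$, corresponding to an inclusion $\iota\colon C\times\bZ\to\pi$. Thus a homotopy equivalence $X\to X_0$ gives a marking of the double cover $X'$ of $X$.

\begin{proposition}\label{prop:shift}
There exist $\sigma\in L_5^s(\bZ\pi)$ and $N>0$ with the following property. Suppose that $W$ is a topological normal cobordism from the identity of $X_0$ to a simple homotopy equivalence $X\to X_0$, with surgery obstruction $k\sigma$. Then $\rho_\chi(X')=kN$ for all $\chi\neq 1$.
\end{proposition}
\begin{proof}
The signatures $\sign_\chi$, one for each pair $\{\chi,\bar\chi\}$, define a homomorphism $L^s_4(\bZ C)\to\bZ^{(p+1)/2}$ with finite cokernel (see Wall \cite[Chapter 13A]{W}). We may therefore choose $x\in L_4^s(\bZ C)$ with $\sign(x)=0$, such that $\sign_\chi(x)$ has the same non-zero value for all $\chi\neq 1$. Let $\sigma=\iota_*(x\times S^1)$. By the double coset formula, the double cover $W'$ of $W$ has surgery obstruction $y\times S^1$, where $y=k(x+\tau_*x)$. Since $\tau$ interchanges $\chi$ and $\bar\chi$, we have $\sign_\chi(y)=2k\sign_\chi(x)$ for all $\chi$.

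Let $U\subset W'$ be a transverse preimage of $L\times\{pt\}\times I$, with lower boundary $L$. We claim that $\sign_\chi(U)=\sign_\chi(y)$ for all $\chi$, up to a sign fixed by the orientation conventions. To see this, take the product with $\CP^2$, which changes neither surgery obstructions nor signatures. The simple homotopy equivalence on the upper boundary can now be split along $L\times\CP^2$ by \cite{FH}. By Shaneson's theorem \cite{Sh}, the resulting preimage $U^*$ of $L\times I\times\CP^2$ has surgery obstruction $y\in L^h_8(\bZ C)$, so $\sign_\chi(U^*)=\sign_\chi(y)$. The manifolds $U^*$ and $U\times\CP^2$ are bordant relative to the boundary, after adding compact pieces of $\wX\times\CP^2$. These pieces have zero intersection forms. Indeed, $H_4(\wX\times\CP^2;\bC_\chi)$ vanishes for $\chi\neq1$, and is spanned by $\{pt\}\times\CP^2$ for $\chi=1$. This proves the claim.

It follows that $\rho_\chi(X')=\pm2k\sign_\chi(x)$, and we replace $x$ by $-x$ if necessary.
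\end{proof}

Recall that $L_5^s(\bZ\pi)$ is an abelian quotient of the union of the groups $SU_r(\bZ\pi)$ of simple isometries of the hyperbolic forms $H((\bZ\pi)^r)$. The \emph{stable range} $\sr(\sigma)$ of \cite[\S 4]{Ha} is the least $r$ such that $\sigma$ comes from $SU_r(\bZ\pi)$. We fix $r=\sr(\sigma)$ and a matrix $u\in SU_r(\bZ\pi)$ representing $\sigma$. Then $u^k$ represents $k\sigma$, so $\sr(k\sigma)\leq r$ for all $k$.

\begin{proposition}\label{prop:knots}
There are locally flat $2$-spheres $K_k\subset S^4$, with exteriors $E_k$, which satisfy parts \textup{(1)} and \textup{(2)} of Theorem A. The double cover $X_k'$ of $X_k=E_k\cup(S^1\times B^3)$ has a marking for which $\rho_\chi(X_k')=kN$ for all $\chi\neq1$.
\end{proposition}
\begin{proof}
The group $\pi$ is polycyclic, hence good, so Wall realization is available for $E_0$ (see \cite[Theorem 6.5]{W} and \cite[Theorem 11.3A]{FQ}). We recall the construction. Attach $r$ trivial $2$-handles to $E_0\times I$, giving the level $E_0\# r(S^2\times S^2)$. The images under $u^k$ of the first $r$ hyperbolic basis elements have vanishing intersections and self-intersections, and they have algebraic duals. The sphere embedding theorem represents them by disjoint, framed, locally flat spheres with geometric duals. Attaching $3$-handles along these spheres gives a normal cobordism, relative to the boundary, with surgery obstruction $k\sigma$. Its upper end is a simple homotopy equivalence $E_k\to E_0$.

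Seen from above, the $3$-handles are $2$-handles attached to $E_k$ along null-homotopic circles. Since the middle level is spin, we obtain a homeomorphism
$$E_k\# r(S^2\times S^2)\approx E_0\# r(S^2\times S^2)$$
relative to the boundary, with $r$ independent of $k$.

The manifold $E_k\cup(S^2\times D^2)$ is a homotopy $4$-sphere, so it is homeomorphic to $S^4$ by Freedman's theorem. Let $K_k=S^2\times\{0\}$. Parts (1) and (2) now follow. For the last statement, attach $S^1\times B^3\times I$ to the normal cobordism and apply Proposition \ref{prop:shift}.
\end{proof}

\section{Index theory for periodic ends}\label{sec:index}
In this section and the next, $X$ is a \emph{smooth} marked manifold. We choose a connected smooth cross-section $Y$, and a smooth function $f\colon\wX\to\bR$ with $f\circ T=f+1$, such that $Y=f^{-1}(0)$ is a regular level and $f^{-1}[0,1]$ is connected. We also fix a smooth function $\beta\colon\wX\to[0,1]$ with $\beta=1$ where $f\leq0$, and $\beta=0$ where $f\geq1$.

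Take $U$ in Definition \ref{def:rho} to be smooth and connected. The letter $Z$ will denote any of the three manifolds
$$\wX,\qquad L\times\bR,\qquad Z_U=(L\times(-\infty,0])\cup_L U\cup_Y\wX_+ ,$$
with a metric which is periodic outside a compact set. On a cylindrical end, $f$ means the $\bR$-coordinate. For $\delta>0$, let $\Omega^j_\delta$ denote the Sobolev space of $j$-forms of class $L^2_{4-j}$, with weight $e^{\delta|f|}$ on the ends.

The ends of $Z$ are properly homotopy equivalent to those of $L\times\bR$. Hence $H^2_c(Z;\bC_\chi)\cong H^2(Z;\bC_\chi)$, and the intersection form on this space is non-degenerate. We write $b^+_\chi(Z)$ for the dimension of a maximal positive subspace.

\begin{lemma}\label{lem:linear}
For all small $\delta>0$, the complex
$$\Omega^0_\delta(Z;\bC_\chi)\xrightarrow{\ d\ }\Omega^1_\delta(Z;\bC_\chi)\xrightarrow{\ d^+\ }\Omega^+_\delta(Z;\bC_\chi)$$
is Fredholm. Its cohomology groups are $H^0=0$, $H^1\cong H^1_c(Z;\bC_\chi)$, and a space $H^2$ of dimension $b^+_\chi(Z)$. The space $\cH$ of $L^2$ harmonic $2$-forms is isomorphic to $H^2(Z;\bC_\chi)$.
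\end{lemma}
\begin{proof}
We use the Fourier--Laplace criterion of Taubes \cite[\S\S 3--4]{T}. A periodic elliptic complex on $\wX$ gives a complex on $X$ for each $z\in\bC^*$, by twisting with the flat line bundle of holonomy $z$. If these are exact for all $z$ on the circle corresponding to a weight $e^{\pm\delta f}$, then the complex on $\wX$ is exact with that weight. If this holds for the model of each end, then the complex on $Z$ is Fredholm. The discussion below applies equally to $X$ and to $L\times S^1$.

The de Rham complex of $X$, twisted by $(\chi,z)$, is exact unless $(\chi,z)=(1,1)$. Its second cohomology always vanishes. So for $|z|=1$ the Laplacian on $2$-forms is invertible, and $d^+$ is onto. Both properties persist on an annulus about the unit circle. For $z$ in this annulus and $(\chi,z)\neq(1,1)$, the twisted complex $(d,d^+)$ has $H^0=H^2=0$. Its index is zero, since $X$ has zero Euler characteristic and signature, so it is exact. This proves the Fredholm property. Clearly $H^0=0$ on $Z$.

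The inverse of the twisted Laplacian is holomorphic on the annulus. By shifting the contour of integration we see that, for small $\delta$, a harmonic $2$-form with weight $-\delta$ actually has weight $\delta$. In particular $\cH\subset\Omega^2_\delta$, and $H^2$ is dual to the self-dual part $\cH^+$ of $\cH$.

Next we compare the weighted de Rham cohomology $H^j_\delta$ of $Z$ with $H^j_c$, for $j=1,2$. Let $\omega\in\Omega^j_\delta$ be closed, and let $\psi$ be a cut-off function supported in the positive end and equal to $1$ near infinity. We regard $\psi\omega$ as a form on the model $\wX$ of this end. Since $H^{j+1}_c(\wX;\bC_\chi)=0$, there is a compactly supported form $\xi$ with $d\xi=d(\psi\omega)$. The de Rham complex of $\wX$ is exact with weight $e^{\delta f}$, so $\psi\omega-\xi=d\eta$ for some $\eta$ with this weight. Then $\omega-d(\psi\eta)$ vanishes near $+\infty$. Treating the other end in the same way, we find that $H^j_c\to H^j_\delta$ is onto. For $j=1$ it is injective, because a decaying section which is parallel near infinity has compact support. For $j=2$ it is injective, because the isomorphism $H^2_c\to H^2$ factors through it.

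If $a\in\Omega^1_\delta$ and $d^+a=0$, then $da=0$ by Stokes' theorem. This identifies $H^1$. Stokes' theorem also shows that $\cH\to H^2_\delta$ is injective. It is onto, since the $L^2$ projection to $\cH$ of a closed form with compact support has the same periods as that form. The intersection form is positive on $\cH^+$ and negative on $\cH^-$, so $\dim\cH^+=b^+_\chi(Z)$.
\end{proof}

Let $D=d^*\oplus d^+$ be the associated operator on $\Omega^1_\delta$, where the adjoint is taken with respect to the weight. Let $e(Z)$ denote the Euler characteristic.

\begin{lemma}\label{lem:flatindex}
With coefficients in $\bC_\chi$, the complex index of $D$ is
$$\begin{cases}
1-\frac12\big(e(Z)+\sign(Z)\big)&\text{if }\chi=1,\\[2pt]
-\frac12\big(e(Z)+\sign_\chi(Z)\big)&\text{if }\chi\neq1.
\end{cases}$$
\end{lemma}
\begin{proof}
First we check that the Euler characteristic of $H_*(Z;\bC_\chi)$ is independent of $\chi$. The $\bZ C$-chain complexes of $Y$ and of $\wX\simeq L$ are perfect, meaning equivalent to finite projective complexes. By the Mayer--Vietoris triangle, the sum of the complexes of $\wX_-$ and $\wX_+$ is perfect, and hence so is each summand. So the complex of $Z$ is perfect. Our assertion follows from Swan's theorem \cite{Sw} that finitely generated projective $\bZ C$-modules are rationally free.

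By Lemma \ref{lem:linear}, the index is $\dim H^1_c-b^+_\chi$. Write $b_j=\dim H_j(Z;\bC_\chi)$. If $\chi\neq1$ then $H^*_c=H^*$, so $b_0=b_4=0$ and $\dim H^1_c=b_1=b_3$. If $\chi=1$ then $b_0=1$, $b_4=0$ and $\dim H^1_c=b_3=b_1+1$, since there are two ends. In both cases $e(Z)=b_2-2b_1$, and the formulas follow.
\end{proof}

Up to isomorphism, the flat $SU(2)$ connections on $\wX$ are the trivial connection $\theta$ and the connections $\alpha_\chi=\bC_\chi\oplus\bC_{\bar\chi}$, for $\chi\neq1$. They are defined on each $Z$. We have $\ad\alpha_\chi=\bR\oplus\bC_{\chi^2}$, and $\chi^2\neq1$ because $p$ is odd.

Let $A$ be an $SU(2)$ connection on $Z$ which equals one of these, $\gamma_\pm$, near $\pm\infty$. Its \emph{charge} is $\kappa(A)=\frac1{8\pi^2}\int\tr(F_A\wedge F_A)$. The operator $D_A$ with coefficients in the adjoint bundle is Fredholm, and we consider its real index. Any two bundles with these flat structures at infinity differ by connected sum with a bundle over $S^4$. By excision, the number
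$$i(Z;\gamma_-,\gamma_+)=\ind D_A-8\kappa(A)$$
is therefore independent of $A$. The same comparison shows that $\kappa(A)\in\bZ$ if $\gamma_-=\gamma_+$. Applying this on the $p$-fold cover gives $\kappa(A)\in\frac1p\bZ$ in general.

\begin{proposition}\label{prop:index}
We have $i(\wX;\theta,\theta)=3$. For $\chi\neq1$,
$$i(\wX;\theta,\alpha_\chi)=i(L\times\bR;\theta,\alpha_\chi)-\rho_{\chi^2}(X).$$
\end{proposition}
\begin{proof}
Write $\alpha=\alpha_\chi$. We apply excision twice. First we cut along $Y$, where all the connections are taken to be $\theta$, and exchange the positive halves. Then we cut along $L$, where all the connections are taken to be $\alpha$. This gives
\begin{align*}
i(\wX;\theta,\alpha)+i(Z_U;\theta,\theta)&=i(Z_U;\theta,\alpha)+i(\wX;\theta,\theta),\\
i(Z_U;\theta,\alpha)+i(L\times\bR;\alpha,\alpha)&=i(L\times\bR;\theta,\alpha)+i(Z_U;\alpha,\alpha).
\end{align*}
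By Lemma \ref{lem:flatindex}, we have $i(\wX;\theta,\theta)=3$ and $i(L\times\bR;\alpha,\alpha)=1$, and
$$i(Z_U;\alpha,\alpha)-i(Z_U;\theta,\theta)=-2-\big(\sign_{\chi^2}(Z_U)-\sign(Z_U)\big).$$
The compact pieces of $\wX$ and $L\times\bR$ have zero intersection forms, so $Z_U$ has the same signatures as $U$. The result follows by adding the two excision formulas.
\end{proof}

The constant in Theorem B will be
$$c(L)=8+\max_{\chi\neq1}\ i(L\times\bR;\theta,\alpha_\chi).$$

\section{Instantons on the infinite cyclic cover}\label{sec:moduli}
An \emph{instanton} is an anti-self-dual $SU(2)$ connection of finite energy. Its energy measure $\mu_A=\frac1{8\pi^2}|F_A|^2\,d\mathrm{vol}$ has total mass $\kappa(A)$. We use the standard local theory (small energy estimates, Coulomb gauges, compactness and removal of singularities) as presented in \cite[Chapters 2 and 4]{DK}.

Choose an integer $b\geq1$ so that $f^{-1}[0,b]$ contains a loop generating $C$. For an integer $m>b+1$ to be chosen below, let
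$$B_n=f^{-1}[n,n+b+1],\qquad B_n^+=f^{-1}[n-m,n+m],$$
and put $\varepsilon_n(A)=\|F_A\|_{L^2(B_n^+)}$. In the next two lemmas we only consider blocks $B_n^+$ on which the metric is periodic. The constants are independent of $n$ and $A$.

\begin{lemma}\label{lem:block}
There exist $m$ and $\varepsilon_0>0$ with the following property. If $A$ is an instanton with $\varepsilon_n(A)\leq\varepsilon_0$, then there is a flat connection $\gamma$ on $\wX$, and a gauge over $B_n$, in which
$$\|A-\gamma\|_{C^j(B_n)}\leq c_j\,\varepsilon_n(A)\quad\text{for all }j.$$
\end{lemma}
\begin{proof}
By periodicity we may take $n=0$. Write $\varepsilon=\varepsilon_0(A)$ for the norm of the curvature on $B_0^+$, which we assume small. Cover $B_0$ by finitely many small balls with connected intersections, and join their centres to a base point by fixed paths. Each pair of intersecting balls then determines a loop $\ell_{ij}$. Let $\ell$ be a loop generating $C$. In $\wX$, each $\ell_{ij}$ is homotopic to a power $\ell^{n_{ij}}$, and $\ell^p$ is null-homotopic. Choose $m$ so that finitely many smooth homotopies witnessing this lie in the interior of $B^+_0$.

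The small energy estimate gives $|F_A|=O(\varepsilon)$ on these homotopies. If $h$ is the holonomy around $\ell$, it follows that $h^p=1+O(\varepsilon)$. Considering eigenvalues, we find $h_0\in SU(2)$ with $h_0^p=1$ and $h=h_0+O(\varepsilon)$. The holonomy around $\ell_{ij}$ is then $h_0^{n_{ij}}+O(\varepsilon)$. Let $\gamma$ be the flat connection defined by $h_0$.

On each ball choose a Coulomb gauge, normalized at the centre by parallel transport along the chosen path. The connection forms are $O(\varepsilon)$ in every $C^j$ norm. The transition functions are within $O(\varepsilon)$ of the constants $h_0^{n_{ij}}$, which form a cocycle for $\gamma$. So the local identifications with $\gamma$ agree up to $O(\varepsilon)$. Regarding the bundles as quaternionic line bundles, we average these identifications by a partition of unity and rescale to unit length. This gives the required gauge.
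\end{proof}

We take the threshold $\varepsilon_0$ small enough that $\gamma$ is unique up to isomorphism, and is the same for adjacent blocks which both satisfy the hypothesis.

\begin{lemma}\label{lem:decay}
After decreasing $\varepsilon_0$, there exists $\delta_1>0$ with the following property. Suppose that an instanton $A$ satisfies $\|F_A\|_{L^2}\leq\varepsilon_0$ on the region $f\geq n_0-m$. Then all the blocks $B_n$ with $n\geq n_0$ determine the same flat connection $\gamma$, and there is a gauge on the region $f\geq n_0$ in which
$$|\nabla^j(A-\gamma)|\leq c_j'\,e^{-\delta_1(f-n_0)}\quad\text{for all }j.$$
The same holds on the negative end.
\end{lemma}
\begin{proof}
The first assertion has just been noted. Let $J(n)$ be the energy of $A$ in the region $f\geq n$. For $n'\gg n\geq n_0$, use Lemma \ref{lem:block} to cut $A$ off to $\gamma$ inside $B_n$ and $B_{n'}$, and extend by $\gamma$ on both sides. The charge of the new connection is an integer. It is small, so it is zero. The two cut-off regions contribute $O(\varepsilon_n^2+\varepsilon_{n'}^2)$ to the charge, and the region between them contributes its energy. Letting $n'\to\infty$ gives
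$$J(n+m)\leq c\,\big(J(n-m)-J(n+m)\big)$$
for a constant $c$. Hence $J(n)$ and $\varepsilon_n$ decay at a fixed exponential rate.

The overlap $B_n\cap B_{n+1}$ is connected and carries a generator of $C$. On it, the two gauges from Lemma \ref{lem:block} differ by an automorphism of $\gamma$ whose covariant derivative is $O(\varepsilon_n+\varepsilon_{n+1})$. This automorphism is therefore within $O(\varepsilon_n+\varepsilon_{n+1})$ of a parallel one, and the parallel one extends over $\wX$. We adjust the gauges in succession by these parallel automorphisms, and interpolate on the overlaps.
\end{proof}

Fix $\delta<\delta_1$ as in Lemma \ref{lem:linear}. Every instanton on $\wX$ has flat limits $\gamma_\pm$, and in a suitable gauge it differs by an element of $\Omega^1_\delta$ from a connection which is flat outside a compact set. So its index and charge are governed by Section \ref{sec:index}.

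Let $\cG_0$ be the group of gauge transformations $g$ with $g-1\in\Omega^0_\delta$. It acts freely, with local slices given by the weighted Coulomb condition. When both limits are $\theta$, we also use the larger group $\cG$ of gauge transformations which are asymptotic in this sense to constants at the two ends. Thus $\cG/\cG_0=SU(2)\times SU(2)$.

\begin{lemma}\label{lem:generic}
After a generic change of the metric inside a ball, every non-flat instanton $A$ on $\wX$ is irreducible and has $D_A$ surjective. In particular, $\ind D_A\geq0$.
\end{lemma}
\begin{proof}
Suppose that a non-flat instanton is reducible on some open set. Then its adjoint bundle has a parallel real line subbundle over the whole manifold \cite[\S 2]{KM}. This line bundle is trivial, since $H^1(\wX;\bZ/2)=0$. So the connection is abelian, and its curvature is a non-zero $L^2$ harmonic $2$-form. This contradicts Lemma \ref{lem:linear}, since $H^2(\wX;\bC)=0$.

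We can now apply the generic metrics argument of Freed and Uhlenbeck (see \cite[Chapter 3]{FU}, \cite[\S 4.3]{DK}). Its main step is local. If an element of the cokernel of $d_A^+$ annihilates all variations of the metric in a ball, then either $A$ is reducible on an open set, or the element vanishes on an open set and hence everywhere. So the moduli spaces of non-flat instantons modulo $\cG_0$, parametrized by the metrics, are Banach manifolds. There are countably many of them, and the Sard--Smale theorem completes the proof.
\end{proof}

We fix such a metric. Let $\cM_0$ and $\cM$ be the spaces of instantons of charge one with limits $(\theta,\theta)$, modulo $\cG_0$ and $\cG$ respectively. By Proposition \ref{prop:index}, $\cM_0$ is a manifold of dimension $8+3=11$. The group $(SU(2)\times SU(2))/\{\pm1\}$ acts freely on it, so $\cM$ is a $5$-manifold. We give
$$\bM=\cM\sqcup\wX$$
the Uhlenbeck topology, in which $[A_i]$ converges to $x\in\wX$ when $\mu_{A_i}$ converges to the unit mass at $x$.

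\begin{proposition}\label{prop:collar}
The space $\bM$ is a topological $5$-manifold with boundary $\wX$.
\end{proposition}
\begin{proof}
This is the collar theorem of Donaldson and Taubes (see \cite{D1} and \cite[Chapter 9]{FU}), which is extended to periodic ends in \cite{T}. The standing hypotheses of \cite{T} exclude non-trivial flat connections, so we check that the construction applies here, following \cite[\S\S 7.2, 7.3, 8.2]{DK}.

The construction grafts the standard instanton of scale $\lambda$ onto $\theta$ at a point near $x$, and corrects the result by a contraction mapping. It then shows that every instanton close to $x$ is obtained in this way. All the estimates which involve $\lambda$ take place in a fixed ball about $x$. We keep the norms of \cite{DK} on a compact set containing this ball, and use our weighted norms on the ends. Outside the ball, the argument requires the following four facts.
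\begin{enumerate}
\item[(a)] Multiplication is bounded in these norms. This holds because $\delta>0$.
\item[(b)] The operator $d^+$ at $\theta$ has a bounded right inverse. This follows from Lemma \ref{lem:linear} and elliptic regularity, since $b^+(\wX)=0$.
\item[(c)] The deformation complex of $\theta$ for the group $\cG$ is Fredholm, with $H^0=\su(2)$ and $H^1=0$. By Lemma \ref{lem:linear}, the complex for $\cG_0$ has $H^0=0$ and $H^1=d\beta\otimes\su(2)$. Passing to $\cG$ adds $\beta\otimes\su(2)$ and $(1-\beta)\otimes\su(2)$ in degree zero, which gives the claim.
\item[(d)] If $[A_i]\to x$, then after gauge transformations $A_i\to\theta$ in these norms, outside any ball about $x$. On compact sets this is Uhlenbeck's theorem. Lemma \ref{lem:decay} shows that the flat limit is $\theta$, and gives uniform decay at the rate $\delta_1>\delta$ on the ends.
\end{enumerate}
Thus $\theta$ has the same deformation cohomology as the trivial connection on $S^4$. There is no obstruction, and the stabilizer of $\theta$ absorbs the gluing parameter. A neighbourhood of $x$ in $\bM$ is therefore parametrized homeomorphically by the centre and the scale $\lambda\in[0,\lambda_0)$.
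\end{proof}

We now define a continuous function $s\colon\bM\to[0,1]$ by
$$s([A])=\int_{\wX}\beta\,d\mu_A,\qquad s(x)=\beta(x)\ \text{ for }x\in\wX.$$
It measures how much of the energy lies on the negative side of the cross-section. The next result is the only place where the $\rho$-invariants are used.

\begin{proposition}\label{prop:proper}
Suppose that $\rho_\chi(X)>c(L)$ for all $\chi\neq1$. Then $s$ is proper over the open interval $(0,1/p)$.
\end{proposition}
\begin{proof}
The restriction of $s$ to $\wX$ is proper over $(0,1)$. So it is enough to find a convergent subsequence of any sequence $[A_i]\in\cM$ with $s([A_i])\to s_0\in(0,1/p)$.

After passing to a subsequence, $A_i$ converges modulo gauge to an instanton $A$, on compact sets away from finitely many points. The measures $\mu_{A_i}$ converge on compact sets to a measure $\mu$, which is $\mu_A$ plus positive integer masses at those points. We may also assume that the limits
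$$\kappa_\pm=\lim_{n\to\infty}\ \lim_{i\to\infty}\ \mu_{A_i}\{\pm f\geq n\}$$
exist. They record the energy which escapes along the two ends, and
$$1=\kappa_-+\mu(\wX)+\kappa_+,\qquad s_0=\kappa_-+\int\beta\,d\mu.$$

We claim that $\kappa_-\in\frac1p\bZ$. If $n$ is large, and $i$ is large compared with $n$, then $\varepsilon_{-n}(A_i)$ is small. Using Lemma \ref{lem:block}, cut $A_i$ off inside $B_{-n}$, and extend it by a flat connection on the positive side. The result has charge in $\frac1p\bZ$. This charge differs from $\mu_{A_i}\{f\leq-n\}$ by $O(\varepsilon_{-n}(A_i)^2)$, and the claim follows on taking limits.

Since $\kappa_-\leq s_0<1/p$, we conclude that $\kappa_-=0$ and $\mu\neq0$. Lemma \ref{lem:decay} now applies to the $A_i$ on a fixed neighbourhood of $-\infty$, and shows that $A$ has limit $\theta$ there.

If $\mu$ has an atom at a point $x$, then this atom carries all the energy, and $[A_i]\to x$ in $\bM$. Otherwise $A$ is a non-flat instanton with $0<\kappa(A)\leq1$. If its limit at $+\infty$ were $\alpha_\chi$, then Proposition \ref{prop:index} would give
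$$\ind D_A=8\kappa(A)+i(L\times\bR;\theta,\alpha_\chi)-\rho_{\chi^2}(X)\leq c(L)-\rho_{\chi^2}(X)<0,$$
contrary to Lemma \ref{lem:generic}. So both limits are $\theta$, and $\kappa(A)$ is an integer. It follows that $\kappa(A)=1$ and $\kappa_+=0$. The uniform decay in Lemma \ref{lem:decay} then shows that $[A_i]\to[A]$ in $\cM$.
\end{proof}

We need two further properties of the moduli space. Neither depends on the $\rho$-invariants.

\begin{lemma}\label{lem:top}
The manifold $\bM$ is orientable, and the classifying map $\wX\to BC$ extends over $\bM$.
\end{lemma}
\begin{proof}
The group $\cG_0$ has the same components as the group of compactly supported gauge transformations. The primary obstruction to deforming one of these to the identity gives a homomorphism
$$\deg\colon\pi_0(\cG_0)\to H^3_c(\wX;\pi_3(S^3))\cong H_1(\wX;\bZ)=C.$$
Its kernel is a quotient of $H^4_c(\wX;\pi_4(S^3))=\bZ/2$, generated by a gauge transformation $g_0$ supported in a ball.

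The orientation character of $\cM_0$ factors through the action of $\pi_0(\cG_0)$ on the orientations of the determinant line of $D_A$. The element $g_0$ acts trivially, by the usual stabilization argument \cite[\S 5.4]{DK}. Namely, extending the structure group to $SU(3)$ adds to $D_A$ a complex linear operator and a constant operator, and $\pi_4(SU(3))=0$. Since $C$ has odd order, the whole group acts trivially. So $\cM_0$ is orientable, and so is its quotient $\cM$ by a free action of a compact connected group.

Since $SU(2)\times SU(2)$ is simply connected, $\pi_0(\cG)=\pi_0(\cG_0)$. The element $-1\in\cG$ has degree zero, again because $p$ is odd. A loop in $\cM$ lifts to a path of connections whose ends differ by some $g\in\cG$, and we assign to it the value $\deg(g)$. This defines a class
$$a\in H^1(\cM;C)=H^1(\bM;C).$$
The mapping torus of $g$ is an $SU(2)$ bundle over $\wX\times S^1$, trivialized at infinity. Up to sign, $\deg(g)$ is the second component of its Chern class
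$$c_2\in H^4_c(\wX\times S^1)=H^4_c(\wX)\oplus H^3_c(\wX).$$

Now take a loop $\ell$ in $\wX$, and push it slightly into $\cM$. Outside a tubular neighbourhood of the graph of $\ell$ in $\wX\times S^1$, the connections on the slices are close to $\theta$, by (d) above. The approximately parallel frames give a trivialization there. It agrees with the one at infinity up to maps $S^1\to SU(2)$, which are null-homotopic. So $c_2$ is a multiple of the Poincar\'e dual of the graph, and the multiple is $\pm1$ because the charge is one. Hence $a(\ell)=\pm[\ell]$, with a sign independent of $\ell$. The class $\pm a$ defines the required extension.
\end{proof}

\section{Applications}

\begin{proof}[The proof of Theorem B]
Suppose that $X$ is smooth, and that $\rho_\chi(X)>c(L)$ for all $\chi\neq1$. By Proposition \ref{prop:collar} and Lemma \ref{lem:top}, $\bM$ is an oriented manifold with boundary $\wX$. By Proposition \ref{prop:proper}, we can pull back a generator of $H^1_c((0,1/p);\bZ)$ along $s$, obtaining a class $v\in H^1_c(\bM;\bZ)$. Since $s=\beta$ on the boundary, the restriction of $v$ to $\wX$ is Poincar\'e dual to $\pm[Y]$.

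The Poincar\'e dual of $v$ is thus an element of $H_4(\bM,\wX;\bZ)$ with boundary $\pm[Y]$. So $[Y]$ vanishes in $H_3(\bM;\bZ)$. By Lemma \ref{lem:top}, it also vanishes in $H_3(BC;\bZ)$. But $Y$ represents a generator of $H_3(BC;\bZ)\cong\bZ/p$, and this is a contradiction.
\end{proof}

\begin{proof}[The proof of Theorem A]
We take the knots $K_k$ of Proposition \ref{prop:knots}, which satisfy (1) and (2). Suppose that $kN>c(L)$. If $E_k$ had a smooth structure, then so would $X_k=E_k\cup(S^1\times B^3)$, since homeomorphisms of $3$-manifolds are isotopic to diffeomorphisms. The double cover $X_k'$ would then be a smooth marked manifold with $\rho_\chi(X_k')=kN>c(L)$ for all $\chi\neq1$. This contradicts Theorem B.

If $K_k$ were a smooth submanifold in some smoothing of $S^4$, then the complement of an open smooth tubular neighbourhood would be homeomorphic to $E_k$, by the uniqueness of normal bundles \cite[\S 9.3]{FQ}. So this is also impossible, and (3) is proved.

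Finally, equivalent knots have homeomorphic exteriors. Every homeomorphism of $S^1\times S^2$ extends over $S^1\times B^3$, so they give homeomorphic manifolds $X_k$, and hence homeomorphic double covers. The group $C\times\bZ$ has only finitely many automorphisms. By Lemma \ref{lem:rho}, a given manifold therefore has only finitely many values of $\rho_\chi$ as its marking varies. It follows that each knot type occurs for only finitely many $k$.
\end{proof}

\begin{remark}
For large $k$, the number of copies of $S^2\times S^2$ needed to make the exterior of $K_k$ smoothable lies between $1$ and $\sr(\sigma)$. We have not computed $\sr(\sigma)$ or the best value of $c(L)$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{CS} S.~E. Cappell and J.~L. Shaneson, \emph{On four dimensional surgery and applications}, Comment. Math. Helv. \textbf{46} (1971), 500--528.

\bibitem{CG} A.~Conway and D.~Galvin, \emph{Non-smoothable surfaces in the $4$-sphere}, arXiv:2603.22202.

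\bibitem{D1} S.~K. Donaldson, \emph{An application of gauge theory to four-dimensional topology}, J. Differential Geom. \textbf{18} (1983), 279--315.

\bibitem{D2} S.~K. Donaldson, \emph{Connections, cohomology and the intersection forms of $4$-manifolds}, J. Differential Geom. \textbf{24} (1986), 275--341.

\bibitem{DK} S.~K. Donaldson and P.~B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem{FH} F.~T. Farrell and W.~C. Hsiang, \emph{Manifolds with $\pi_1=G\times_\alpha T$}, Amer. J. Math. \textbf{95} (1973), 813--848.

\bibitem{FS} R.~Fintushel and R.~J. Stern, \emph{Pseudofree orbifolds}, Ann. of Math. \textbf{122} (1985), 335--364.

\bibitem{FU} D.~S. Freed and K.~K. Uhlenbeck, \emph{Instantons and four-manifolds}, 2nd ed., Springer, 1991.

\bibitem{FQ} M.~H. Freedman and F.~Quinn, \emph{Topology of $4$-manifolds}, Princeton University Press, 1990.

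\bibitem{Fu} M.~Furuta, \emph{Homology cobordism group of homology $3$-spheres}, Invent. Math. \textbf{100} (1990), 339--355.

\bibitem{Ha} I.~Hambleton, \emph{A stability range for topological $4$-manifolds}, arXiv preprint (2022), version of June 30, 2023.

\bibitem{Hi} J.~A. Hillman, \emph{Four-manifolds, geometries and knots}, Geom. Topol. Monogr. \textbf{5}, 2002.

\bibitem{KPR} D.~Kasprowski, M.~Powell and A.~Ray, \emph{Counterexamples in $4$-manifold topology}, EMS Surv. Math. Sci. \textbf{9} (2022), 193--249.

\bibitem{KM} P.~B. Kronheimer and T.~S. Mrowka, \emph{Embedded surfaces and the structure of Donaldson's polynomial invariants}, J. Differential Geom. \textbf{41} (1995), 573--734.

\bibitem{Ku} K.~Kuga, \emph{Representing homology classes of $S^2\times S^2$}, Topology \textbf{23} (1984), 133--137.

\bibitem{KS} S.~Kwasik and R.~Schultz, \emph{Toral and exponential stabilization for homotopy spherical spaceforms}, Math. Proc. Cambridge Philos. Soc. \textbf{137} (2004), 571--593.

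\bibitem{Ru} L.~Rudolph, \emph{Some topologically locally-flat surfaces in the complex projective plane}, Comment. Math. Helv. \textbf{59} (1984), 592--599.

\bibitem{Sh} J.~L. Shaneson, \emph{Wall's surgery obstruction groups for $G\times Z$}, Ann. of Math. \textbf{90} (1969), 296--334.

\bibitem{Sw} R.~G. Swan, \emph{Induced representations and projective modules}, Ann. of Math. \textbf{71} (1960), 552--578.

\bibitem{Ta1} M.~Taniguchi, \emph{Instantons for $4$-manifolds with periodic ends and an obstruction to embeddings of $3$-manifolds}, Topology Appl. \textbf{243} (2018), 1--32.

\bibitem{Ta2} M.~Taniguchi, \emph{Seifert hypersurfaces of $2$-knots and Chern--Simons functional}, Quantum Topol. \textbf{13} (2022), 335--405.

\bibitem{T} C.~H. Taubes, \emph{Gauge theory on asymptotically periodic $4$-manifolds}, J. Differential Geom. \textbf{25} (1987), 363--430.

\bibitem{W} C.~T.~C. Wall, \emph{Surgery on compact manifolds}, 2nd ed., American M athematical Society, 1999.

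\bibitem{Z} E.~C. Zeeman, \emph{Twisting spun knots}, Trans. Amer. Math. Soc. \textbf{115} (1965), 471--495.

\end{thebibliography}
\end{document}
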